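\documentclass[10pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\lat}{\mathbb{L}}
\newcommand{\HA}{H_\A(\beta)}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\rk}{rk}

\title{Differential Galois groups and algebraic solutions of irreducible
$\A$-hypergeometric systems in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the theorem of Beukers and Heckman on the Galois group of ${}_nF_{n-1}$ to non-resonant $\A$-hypergeometric systems. Three elementary operations bring every system to reduced form. We show that the monodromy group of a reduced system is primitive, unless the system describes the roots of a polynomial in one variable. If the $\A$-discriminant is non-trivial and the rank exceeds 8, the Galois group is special linear, orthogonal or symplectic, except in three explicit series. Without any hypothesis on the discriminant, these series contain all but finitely many reduced systems with algebraic solutions, in all dimensions taken together. One of the series is new and consists of periodic nested radicals.
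\end{abstract}

\section{Introduction}

The $\A$-hypergeometric systems of Gelfand, Graev, Kapranov and Zelevinsky \cite{GKZ89,GKZ90} include most classical hypergeometric equations. In one variable their monodromy is well understood. Schwarz \cite{Sch} found the algebraic Gauss functions. Beukers and Heckman \cite{BH} determined the differential Galois group of every irreducible ${}_nF_{n-1}$ and listed the finite ones. In several variables, a criterion of Beukers \cite{Be10} decides whether a given system has algebraic solutions, and monodromy matrices can be computed under additional hypotheses \cite{Be16}. Lists of algebraic functions exist for the families of Appell, Lauricella and Horn \cite{Sas,CW,Ka97,Ka00,Bod12}, and Bod \cite{Bod14} treated all normal configurations on a line or in a plane.

Here we allow configurations of any dimension, normal or not, and complex parameters.

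\begin{defn}
Let $\A=(a_1,\dots,a_N)$ be a list of vectors generating $\Z^r$, with $h(a_i)=1$ for a linear form $h$. Let $\lat\subset\Z^N$ be the lattice of relations, of rank $d=N-r$. For $\beta\in\C^r$, the system $\HA$ is
\[
\partial^{l_+}\Phi=\partial^{l_-}\Phi\quad(l=l_+-l_-\in\lat),\qquad \sum_i a_iz_i\partial_i\Phi=\beta\Phi .
\]
It is \emph{non-resonant} if $\beta+\Z^r$ misses the complex span of every facet of the convex hull $Q(\A)$.
\end{defn}

\emph{All systems in this paper are non-resonant.} If $\A$ is not a pyramid, this is the same as irreducible \cite{GKZ90,SW12}. We write $V$ for the local system of solutions, $n=\vol(Q(\A))$ for its rank (the normalized volume), and $G\subset GL_n(\C)$ for the monodromy group. The Zariski closure of $G$ is the differential Galois group, and the solutions are algebraic exactly when $G$ is finite. Let $\mathcal G$ be the derived group of the identity component of this closure.

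Call $\A$ a \emph{join} if it splits into non-empty parts with $\Z^r=\Z\A_1\oplus\Z\A_2$. The solution space is then a tensor product. If $a_i=a_j$ for some $i\ne j$, the solutions come from a smaller system by substituting $z_i+z_j$ for one variable. A third reduction comes from the multiplication formula for $\Gamma$, and is best expressed in terms of hyperplanes.

\begin{defn}
Suppose that $\A$ is not a pyramid. Let $E=\{\gamma\in\C^N\mid\sum\gamma_ia_i=\beta\}$, and let $b_i$ be the $i$-th coordinate function on $\lat$. The \emph{arrangement} of $\HA$ consists of the hyperplanes $\gamma_i=k$ of $E$, for all $i$ and all $k\in\Z$. They are counted with multiplicity, and each is marked with the \emph{ray} $\R_{>0}b_i$ of its normal. Two systems are \emph{equivalent} if their arrangements correspond under an affine isomorphism with rational linear part. A \emph{period} is a translation preserving the arrangement. The system is \emph{reduced} if $\A$ is not a join, has no repeated point, and every period lies in $\lat$.
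\end{defn}

Every non-pyramidal system is equivalent to one whose periods lie in its lattice of relations, and is solved by substituting monomials with fractional exponents in the solutions of the latter (Lemma~\ref{mellin}). The other two reductions lower $d$ or split off a monomial. So it suffices to study reduced systems. The exceptions in our theorems are given in Table~\ref{tab}.

\begin{table}[ht]
\centering
\caption{The three series. The ray of a hyperplane is that of the form on the left.}\label{tab}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{llll}
\toprule
Type & Hyperplanes & Conditions & Rank\\
\midrule
I & $\gamma_i\in\Z$, where & $0=k_1<\dots<k_N$ coprime, & $k_N$\\
 & $\sum\gamma_i=0$, $\ \sum k_i\gamma_i=-\rho$ & $N\ge3$, $\ \rho\notin\Z$ & \\
II & $s\in\frac1a\Z\cup\frac1b\Z$, $\ -s\in\frac1{a+b}\Z\setminus\Z$ & $a,b\ge1$ coprime & $a+b-1$\\
III & $u_{l+1}-e_lu_l\in\Z$, $\ u_l\in\frac1{e_l}\Z\setminus\Z$ & $l\in\Z/d$, $\ d\ge2$, $\ e_l\ge2$ & $e_1\cdots e_d-1$\\
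\bottomrule
\end{tabular}
\end{table}

Type I is solved by the powers $x^\rho$ of the roots of $\sum z_ix^{k_i}$, as has been known since Mellin and Mayr (see \cite{Stu}). Type II is the series with group $S_{n+1}$ in \cite{BH}. Type III appears to be new. It is solved by the periodic nested radicals $t_l=x_l(1+t_{l-1})^{1/e_l}$. The isolated triangle $\A_{11}$ in Bod's list turns out to be its member $(2,2,2)$.

Recall that $\A$ is \emph{defective} if its discriminant is constant \cite{GKZ94}. This never happens if a point of $\A$ lies in the interior of $Q(\A)$. Call an arrangement \emph{symmetric} if some point reflection of $E$ takes each hyperplane to one with the same ray and multiplicity. Our main results are the following two theorems.

\begin{thm}\label{galois}
Let $\HA$ be reduced and not equivalent to a system in Table~\ref{tab}. Then $G$ is primitive, and either $G$ is finite or $\mathcal G$ is irreducible. If $\A$ is not defective, then either $G$ is finite and $n\le8$, or
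\[
\mathcal G=\begin{cases}
SL_n&\text{if $n=2$ or the arrangement is not symmetric,}\\
Sp_n&\text{if $n\ge3$, it is symmetric and $h(\beta)+\frac{r-1}2\in\Z$,}\\
SO_n&\text{otherwise.}
\end{cases}
\]
\end{thm}

\begin{thm}\label{schwarz}
There is a finite list of pairs $(\A,\beta \bmod \Z^r)$, independent of $r$ and $N$, with the following property. A reduced system has algebraic solutions if and only if it is isomorphic to one on the list, or is equivalent to a system of type I with $\rho\in\Q$, of type II or of type III. The non-defective members of the list have rank at most $8$.
\end{thm}

\begin{cor}
If the identity component of the Galois group of a reduced system is solvable, then the solutions are algebraic or the system is equivalent to one of type I.
\end{cor}

We do not enumerate the finite list, and for defective $\A$ we do not identify $\mathcal G$. The defective case of Theorem~\ref{schwarz} uses the classification of finite simple groups. Nothing else in the paper does.

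Section~\ref{s2} collects the tools and treats the three series. In Section~\ref{s3} we restrict $V$ to lines parallel to the coordinate axes, and deduce that blocks of imprimitivity have dimension 1. Section~\ref{s4} translates such a block system into combinatorics of the arrangement. This leads to type I in Section~\ref{s5} and to types II and III in Section~\ref{s6}. The two theorems are proved in Sections~\ref{s7} and~\ref{s8}.

\section{Arrangements and discriminants}\label{s2}

A \emph{face} $F$ is the set of points of $\A$ on a face of $Q(\A)$, possibly $Q(\A)$ itself. We call $F$ \emph{singular} if $\dim F>0$ and its discriminant $\Delta_F$ is not constant. Then $F$ is not a pyramid, and $\Delta_F$ involves exactly the variables belonging to $F$. For a vertex $a$, let $\Delta_a$ be the corresponding variable. With $\pi$ the projection along $\R F$, put
\[
m_F=[\Z^r\cap\R F:\Z F]\cdot\vol\bigl(Q(\pi\A)\setminus Q(\pi(\A\setminus F))\bigr),\qquad m_\A=1 .
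\]
For a vertex, $m_a$ is the volume of $Q(\A)\setminus Q(\A\setminus a)$. We use the following published facts, the last two for configurations without repeated points.

\begin{itemize}
\item[(F1)] The $D$-module of $\HA$ is regular holonomic and simple, and each $\partial_i$ acts bijectively on it. The dual of $V$ belongs to the parameter $-\beta$. The operator $\partial_i$ maps the solutions for $\beta$ bijectively to those for $\beta-a_i$. See \cite[Theorem 4.6]{GKZ90}, \cite[\S3]{SW09}, \cite{Sai} and \cite[Theorem 2.1]{Be11}.
\item[(F2)] The singular locus of $V$ is the zero set of $E_\A=\prod\Delta_F^{m_F}$, the product over vertices and singular faces. The conormal variety of $\Delta_F=0$ has multiplicity $m_F$ in the characteristic cycle \cite{GKZ89}, \cite[Theorem 4.21]{SW08}. As the module is simple, the local monodromy $g_F$ satisfies $\rk(g_F-1)=m_F$.
\item[(F3)] The Newton polytope of $E_\A$ is the secondary polytope. Its edge directions are the primitive relations $w$ of the circuits of $\A$. The part of $E_\A$ on such an edge is a monomial times a power of $z^w-x_0$, for a constant $x_0$ \cite[Chapters 7 and 10]{GKZ94}.
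\end{itemize}

By (F3) every circuit lies in a singular face. If $\A$ is not a join, its matroid is connected, so any two points lie in a common circuit. Hence
\begin{equation}\label{cover}
\text{the singular faces through any given point cover }\A .
\end{equation}

Complements of proper faces are the supports of the non-negative relations among the $b_i$. So non-resonance says that the normals of the hyperplanes through a point of $E$ never satisfy a non-trivial non-negative relation. Equivalence preserves this condition.

\begin{lem}\label{mellin}
Suppose that $\A$ is not a pyramid.
\begin{itemize}
\item[(a)] Let $\beta'=\beta+\sum c_ia_i$. The local system for $\beta'$ is isomorphic to $z^c\otimes V$ if and only if translation by $c$ takes the arrangement for $\beta$ to that for $\beta'$.
\item[(b)] There is an equivalent system $H'$ whose lattice of relations is the group of periods. Up to a monomial factor, $V$ is spanned by the solutions of $H'$ evaluated at constant multiples of fractional monomials in $z$.
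\end{itemize}
\end{lem}

\begin{proof}
We use the Mellin transform as in \cite{LS}. On $(\C^*)^N$ the $D$-module is a monomial times the pullback of a simple module $\mathcal M$ on $\mathrm{Hom}(\lat,\C^*)$. The $z_i\partial_i$ act on $\mathcal M$ as the coordinates of $E$, and the $z^l$ as shifts. By the defining equations, $\C(E)\otimes\mathcal M$ is the one-dimensional difference module of $\prod\Gamma(1+\gamma_i)^{-1}$. Any two non-zero submodules of it intersect, so $\mathcal M$ is its only simple submodule. Thus $\mathcal M$ and the difference module determine each other.

The divisors of the shift quotients of the product, taken modulo $\lat$, give the arrangement, with opposite rays counted with opposite signs. By non-resonance nothing cancels. Conversely, by the multiplication formula, the arrangement determines the difference module up to an exponential factor that depends only on the $b_i$. This proves (a).

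The periods form a lattice $\Lambda$ containing $\lat$ with finite index. Write each $\Lambda$-orbit of hyperplanes as $\ell_j\in\Z$, where the linear part of $\ell_j$ lies on the given ray. These linear parts have sum zero, since the sum counts signed crossings, and they embed $\Lambda$ as a saturated lattice. So the $\ell_j$ are the coordinates $\gamma_j$ of an equivalent system $H'$. The direct image of its module under $\mathrm{Hom}(\Lambda,\C^*)\to\mathrm{Hom}(\lat,\C^*)$ is semisimple, and is torsion free of rank one over $\C[E]$. Hence it is simple, and is a translate of $\mathcal M$.
\end{proof}

\begin{prop}\label{series}
The systems in Table~\ref{tab} are non-resonant and have the stated rank. Their solutions are algebraic, except in type I with $\rho\notin\Q$.
\end{prop}

\begin{proof}
For types I and II see the references in the introduction. In type III take $\lat=\Z^d$, points $p_l$ with $\gamma=u_{l+1}-e_lu_l$, and points $q_{lj}$ with $\gamma=u_l-j/e_l$ for $0<j<e_l$. The relations are $e_lp_l=p_{l-1}+\sum_jq_{lj}$. So $Q(\A)$ is the simplex on the $q_{lj}$. Its volume is the absolute determinant of the forms $u_{l+1}-e_lu_l$, which is $e_1\cdots e_d-1$.

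A non-trivial non-negative relation among the normals involves every $p_l$ and some $q_{lj}$. A point on the corresponding hyperplanes has $u_l\notin\Z$ and $e_lu_l\in\Z$. But then $u_{l+1},u_{l+2},\dots$ are integers, and so is $u_l$. This proves non-resonance.

Define algebraic power series by $t_l=x_l(1+t_{l-1})^{1/e_l}$. Good's inversion formula \cite{Good} gives
\[
\sum_{k\in\N^d}\ \prod_{l\in\Z/d}\binom{k_{l+1}/e_{l+1}}{k_l}x_l^{k_l}
=\Bigl(1-\prod_l\frac{t_l}{e_l(1+t_l)}\Bigr)^{-1}.
\]
The part of this series with all $k_l\equiv1 \pmod{e_l}$ is algebraic and non-zero. Put $u_l=k_l/e_l$. By the multiplication formula, this part is the solution $\sum z^\gamma/\Gamma(1+\gamma)$, up to a monomial factor and substitution. By irreducibility all solutions are algebraic.
\end{proof}

\begin{rmk}
For $e=(2,2,2)$ take $q=((0,0),(1,3),(3,2))$ and $p=((1,1),(1,2),(2,2))$ at height 1. Then $\beta=-\frac12\sum q_l\equiv(0,\frac12,\frac12)$. This is the configuration $\A_{11}$ of \cite{Bod14}, with the unique parameter found there.
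\end{rmk}

\emph{From now on $\HA$ is reduced.}

\section{Blocks of dimension at least 2}\label{s3}

\begin{prop}\label{blocks}
The group $G$ preserves no tensor decomposition $V'\otimes V''$ with both factors of dimension at least $2$. If $G$ permutes the summands of $V=V_1\oplus\dots\oplus V_k$ with $k\ge2$, then they have dimension $1$.
\end{prop}

The proof needs four lemmas. For a matrix $g$, let $\nu(g)$ be the rank of $g-1$ and $f(g)$ the largest dimension of an eigenspace, both divided by the size of $g$.

Fix $i$ and a generic line parallel to the $z_i$-axis. Let $g_0$ be the local monodromy on it at $z_i=0$, which is trivial unless $a_i$ is a vertex. Let $g_1,\dots,g_s$ be those at the other finite singular points, and let $G_i$ be the group generated by $g_0,\dots,g_s$. Forgetting $z_i$ is a fibration over a Zariski open set. So $G_i$ is normal in $G$, and each $G$-conjugate of one of $g_1,\dots,g_s$ is $G_i$-conjugate to one of them. The next lemma says that on this line we have an equation of Okubo type.

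\begin{lem}\label{okubo}
The direct image of $V$ on the affine line has no cohomology. In particular
\begin{equation}\label{sum}
\sum_{j=0}^s\nu(g_j)=1,\qquad\text{that is,}\qquad\sum_{F\ni a_i}m_F\deg_{z_i}\Delta_F=n .
\end{equation}
\end{lem}

\begin{proof}
Since $\partial_i$ is bijective, the direct image of the $D$-module along the $z_i$-direction is zero. Apply generic base change to the corresponding intermediate extension.
\end{proof}

\begin{lem}\label{mult}
Let $F$ be a singular face and $a$ a vertex of $F$.
\begin{itemize}
\item[(a)] We have $m_a\ge m_F$ and $m_F\vol(F)\le n$, where $\vol(F)$ refers to the lattice $\Z F$.
\item[(b)] If $m_{F'}=m_a$ for all singular faces $F'\ni a$, then $m_a=1$.
\item[(c)] If $n\ge3$, then $m_F<n/2$.
\end{itemize}
\end{lem}

\begin{proof}
Extend a triangulation of $\A\setminus a$ to $\A$. The simplices through $a$ have total volume $m_a$. Let $\tau$ be a maximal simplex of the induced triangulation of $F$. The projections along $\R F$ of the simplices containing $\tau$ cover the region that defines $m_F$. So these simplices have total volume at least $[\Z F:\Z\tau]\,m_F$. Taking $\tau\ni a$, or summing over all $\tau$, gives (a).

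In (b), choose such a $\tau\ni a$ for each $F'$. Equality forces $\Z\tau=\Z F'$, and forces every simplex through $a$ to contain $\tau$. By \eqref{cover} the chosen simplices together generate $\Z^r$. So there is only one simplex through $a$, and it has volume 1.

By (a) and \eqref{sum} we have $2m_F\le n$. If equality holds, $F$ is the only singular face through $a$. Then $F=\A$ and $n=2$.
\end{proof}

\begin{lem}\label{twist}
Let $n\ge3$ and let $\kappa$ be a character. If $V\otimes\kappa$ is isomorphic to $V$ or $V^*$, then $\kappa$ is the monodromy of a monomial. In the first case $\kappa$ is trivial.
\end{lem}

\begin{proof}
By Lemma~\ref{mult}(c), $\kappa(g_F)=1$ for singular $F$. So $\kappa$ belongs to a monomial $z^c$. Loops in the orbits of the torus $(\C^*)^r$ act on $V$ by scalars. Hence in the first case we may take $\sum c_ia_i=0$. Then $c$ is a period by Lemma~\ref{mellin}, so $c\in\lat$.
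\end{proof}

\begin{lem}\label{tensor}
\begin{itemize}
\item[(a)] We have $f(g'\otimes g'')\le f(g')$. If $\nu(g'\otimes g'')<\frac12$, the factors can be scaled in a unique way so that $\nu(g'),\nu(g'')<\frac12$, and then
\begin{equation}\label{prod}
1-2\nu(g'\otimes g'')\le(1-2\nu(g'))(1-2\nu(g'')).
\end{equation}
\item[(b)] Let $n\ge3$ and $g_j=g_j'\otimes g_j''$ for $0\le j\le s$, scaled as in (a) for $j\ge1$ and with $\nu(g_0')=1-f(g_0')$. If the $g_j'$ have no common fixed vector, then $g_j''=1$ for $j\ge1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $p_{\lambda,k}$ be the number of Jordan blocks with eigenvalue $\lambda$ and size at least $k$, divided by the size of the matrix. These numbers have sum 1 and maximum $f$. The $\mu$-eigenspace of $g'\otimes g''$ has relative dimension $\sum p'_{\lambda,k}\,p''_{\mu/\lambda,k}$. This is at most $\min(f',f'')$. It can exceed $\frac12$ only if the two maximal terms are paired, and is then at most $f'f''+(1-f')(1-f'')$. This gives (a).

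In (b), $1\le\sum\nu(g_j')\le\sum\nu(g_j)=1$. So $\nu(g_j')=\nu(g_j)$, and \eqref{prod} gives $g_j''=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{blocks}]
We may assume $n\ge4$. Suppose that $G$ preserves $V'\otimes V''$. Fix $i$, and suppose that $g_j'\ne1$ for some $j\ge1$. The vectors of $V'$ fixed by all conjugates of $g_1',\dots,g_s'$ form a proper $G$-stable subspace, which is zero. By Lemma~\ref{tensor}(b), $g_F''=1$ for every singular $F\ni a_i$. So singular faces that meet act on the same single factor. By \eqref{cover} this is the same factor for all of them, say $V'$. Then $G$ acts on $\mathrm{End}(V'')\subset\mathrm{End}(V)$ through the abelian group $\pi_1((\C^*)^N)$. A non-scalar eigenvector contradicts Lemma~\ref{twist}.

Now suppose that the $V_j$ have dimension $e\ge2$. By merging blocks we may assume that $G$ permutes them primitively. Then $V$ is the direct image of an irreducible local system $\F$ of rank $e$ on a connected cover $Y$ of degree $k$. Each $G_i$ acts trivially or transitively on the blocks. In the transitive case the generic $z_i$-line is covered by a smooth connected affine curve $C$, and Lemma~\ref{okubo} gives
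\begin{equation}\label{euler}
e\,\chi(C)=\sum_{x\in C}\delta_x ,
\end{equation}
where $\delta_x$ is the codimension of the local invariants of $\F$ at $x$. So $C\cong\C$ or $C\cong\C^*$.

\emph{Step 1: $C\cong\C$.} Otherwise $\F$ has no singularity on $C$, and its monodromy there is generated by one element $\mu$. The stabilizer of $V_1$ conjugates $\mu$ to $\mu^{\epsilon}$, where the character $\epsilon=\pm1$ of the base records whether the two punctures are exchanged. If $\epsilon$ is trivial, $\mu$ is scalar by Schur's lemma. If not, $\mu-\mu^{-1}$ maps $\F$ to $\F\otimes\epsilon$, so it vanishes by Lemma~\ref{twist}, and again $\mu$ is scalar. Therefore $G_i$ identifies the projective spaces of the $V_j$ canonically, and $G$ preserves a decomposition $V=\C^k\otimes V_1$. This was excluded above.

\emph{Step 2: $Y$ is unramified over $z_i=0$.} This is clear if $G_i$ acts trivially. Let $K_i$ be the field generated by the $z_j$ with $j\ne i$. In the transitive case $\C(Y)=K_i(y)$ with $z_i=P_i(y)$ a polynomial. In the trivial case $\C(Y)=K_i'(z_i)$ for a finite extension $K_i'$ of $K_i$.

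For $R\in\R_{>0}^N$ consider the Gauss norm on $\C(z)$ that is trivial on $\C$ and has $|z_j|=R_j$. Let $c(R)$ be the number of its extensions to $\C(Y)$. In the trivial case $c$ does not depend on $R_i$. In the transitive case it is the number of discs making up $\{|P_i(y)|\le R_i\}$, up to conjugation over the completion of $K_i$. Each disc contains a root of $P_i$. So $c$ is non-increasing in $R_i$, and equals 1 for large $R_i$. The loop $z\mapsto e^{2\pi it}z$ acts on $V$ by a scalar, so $Y$ descends to projective space, and $c(tR)=c(R)$ for $t>0$. A monotone function with this invariance is constant. Hence $c=1$ everywhere.

Taking $R_i$ small, we find $P_i=c_0Q^m$ with $Q$ irreducible and $c_0\in K_i$. If $m>1$, then $Y$ has the cyclic subcover $(z_i/c_0)^{1/m}$, whose characters contradict Lemma~\ref{twist}. So $m=1$.

\emph{Step 3.} For some singular face $F$, the element $g_F$ moves a block. Otherwise $Y$ would be an abelian cover, against Lemma~\ref{twist}. Let $a=a_i$ be a vertex of $F$. Then $G_i$ is transitive and $\sum\delta_x=e$ by \eqref{euler}. Each $\rk(g_j-1)$ is the sum of $e(r_x-1)+\delta_x$ over the corresponding fibre, $r_x$ being the ramification index. By Step 2, $m_a\le e\le m_F\le m_a$. So $m_a=e$, and $\delta_x=0$ away from $z_i=0$. Every singular face $F'\ni a$ then has $m_{F'}\ge e$, hence $m_{F'}=m_a$. Lemma~\ref{mult}(b) gives $e=1$, a contradiction.
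\end{proof}

\section{Totally non-resonant systems}\label{s4}

Let $S=E/\lat$. A point $v\in S$ defines a character of $\pi_1((\C^*)^N)=\Z^N$, the monodromy of $z^v$. For generic $\omega\in\mathrm{Hom}(\lat,\R)$, let $U_\omega$ be the region where $l\mapsto-\log|z^l|$ lies far out in the direction of $\omega$. Its fundamental group is $\Z^N$. The bases $(b_i)_{i\in I}$ whose cone contains $\omega$ are complementary to the simplices of a regular triangulation. For each such $I$, take the points of $S$ with $\gamma_i\in\Z$ for all $i\in I$. The resulting $n$ points, with multiplicity, are the characters of $\pi_1(U_\omega)$ on $V$ \cite[\S\S4--5]{Be11}.

The system is \emph{totally non-resonant} if the hyperplanes through any point have independent normals. The next lemma is stated without proof in \cite{Bod14}.

\begin{lem}\label{simple}
If every element of $G$ is diagonalizable, the system is totally non-resonant.
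\end{lem}

\begin{proof}
An eigenvector of $\pi_1(U_\omega)$ is a series $\Phi=\sum_{\gamma\in v+\lat}c_\gamma z^\gamma$. Given two exponents $\gamma,\gamma'$, use (F1) to write $\Phi=\partial^u\Psi$ with all $u_i$ large. The equation for $l=\gamma-\gamma'$, applied to $\Psi$, shows that $(c_\gamma,c_{\gamma'})$ is a multiple of $(1/\Gamma(1+\gamma),1/\Gamma(1+\gamma'))$. So all eigenspaces have dimension 1.

If the normals at some point are dependent, then at some point $v$ they are dependent and also span. They generate a pointed cone, so two different bases among them have overlapping cones. For $\omega$ in the overlap, $v$ is a multiple character, and $\pi_1(U_\omega)$ is not diagonalizable.
\end{proof}

Assume total non-resonance. The components in $S$ of intersections of $d$, $d-1$ and $d-2$ hyperplanes will be called \emph{nodes}, \emph{lines} and \emph{planes}. Each has a \emph{cone}, spanned by the normals of the hyperplanes that contain it. The series $\Phi_v=\sum_{\gamma\in v+\lat} z^\gamma/\Gamma(1+\gamma)$, for the nodes $v$ whose cone contains $\omega$, form a basis of $V$ on $U_\omega$.

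The primitive direction $w$ of a line is the relation of a circuit $Z$. The nodes on the line form two \emph{sides}, cut out by the hyperplanes with $w_j>0$ and by those with $w_j<0$. Each side has $m=\sum_{w_j>0}w_j$ points.

Let $\omega$ cross the wall $w^\perp$ at a generic point. We call the cosets of $\C w$ in $S$ \emph{fibres}. A fibre is \emph{active} if it is a line whose cone contains the crossing point. By (F3), the two regions are joined by a region in which $x=z^w$ varies in an annulus with a small disc around $x_0$ removed. Its fundamental group $\Pi_\omega$ is generated by the central group $\{u\in\Z^N\mid u\cdot w=0\}$, a loop $g$ around $x_0$, and a loop $y$ around $x=0$. The loops $y$ and $yg$ lie in the two regions. The following description is a form of the analytic continuation used in \cite{BoHo}.

\begin{lem}\label{wall}
The eigenspaces of the central group in $V$ correspond to fibres. For an inactive fibre, $g$ acts trivially. For an active fibre, the eigenspace is irreducible of dimension $m$, and $g$ is a pseudo-reflection on it with determinant $(-1)^{|Z|}\exp(2\pi i\sum_{j\in Z}\gamma_j)$.
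\end{lem}

\begin{proof}
Two points of $S$ give the same central character exactly when they lie on one fibre. Group the terms of $\Phi_v$ by cosets of $\Z w$. This gives a Laurent expansion in the remaining variables, with functions of $x$ as coefficients, and it can be continued coefficient by coefficient.

A node on an inactive fibre has the crossing point inside its cone. So it lies on hyperplanes with both signs of $w_j$. The coefficients are then finite sums, and $g$ fixes $\Phi_v$. On an active fibre, a non-zero coefficient identifies the eigenspace with the solution space of an equation ${}_mF_{m-1}$. Its exponents at $0$ and $\infty$ are given by the two sides. As the sides are disjoint, the claims follow from \cite[\S\S2--3]{BH}.
\end{proof}

We consider two situations. Lemma~\ref{simple} applies to both.
\begin{itemize}
\item[(M)] $V$ is a direct sum of one-dimensional subspaces permuted by $G$.
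\item[(S)] $V\oplus\chi\cong\chi\otimes\C^{n+1}$, where $\C^{n+1}$ is a permutation representation and $\chi$ is the monodromy of a monomial $z^o$, with $o\in S$.
\end{itemize}
Call the permuted one-dimensional subspaces \emph{sheets}. The characters of $\pi_1(U_\omega)$ on an orbit of sheets form a coset of a finite group, which we call a \emph{class}. The classes partition the nodes whose cone contains $\omega$, together with one extra point $o$ in case (S). In case (S) every class contains $o$.

\begin{lem}\label{crossing}
At a wall, the classes fall into crossings of the following two kinds.
\begin{itemize}
\item[(1:1)] One class $K_+$ is replaced by one class $K_-$. They meet the same fibres, each in the same number of points. On an active fibre they cut out the two sides. On an inactive fibre they coincide. So the inactive part $K_0=K_+\cap K_-$ is empty or a coset.
\item[(1:2)] One class is replaced by two, or conversely. All three meet the same fibres. These are all active, and $g$ has determinant $-1$ on each.
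\end{itemize}
In case (S), if an active line contains $o$, then it contains all classes and the crossing is (1:2). Moreover $o$ is a node, and the single class is $o+\frac1{n+1}\Z w$.
\end{lem}

\begin{proof}
Let $O$ be an orbit of $\Pi_\omega$ on the sheets, and $\bar O$ its quotient by the central group. Each central eigenspace in the span of $O$ is a monomial representation with basis $\bar O$. The classes correspond to the cycles of $y$ and of $yg$ on $\bar O$. By Lemma~\ref{wall}, $g$ acts on $\bar O$ trivially or as a transposition. Since $y$ and $g$ generate a transitive group, these two cases give (1:1) and (1:2).

If an active line contains $o$, then $\chi$ occurs only once in $V\oplus\chi$, so there is only one orbit $O$. The eigenspace of this line is $\chi\otimes\C^{\bar O}$, so $g$ is a transposition and $|\bar O|=m+1$. Any other eigenspace would be active, of dimension $m$. So there is none. Finally, two classes contain $o$, so $o$ is a node.
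\end{proof}

Two nodes in one class stay together as long as $\omega$ stays in both cones. So it makes sense to call a side \emph{whole} if it lies in a single class.

These rules can be restricted to a plane $P$. Let $\omega$ circle a generic point of the cone of $P$, and intersect all classes with $P$. The walls that are crossed have their fibres parallel to $P$. So the lines of $P$, with the restricted normals, again obey Lemma~\ref{crossing}. The extra point occurs only if $o\in P$.

\section{Systems with monomial monodromy}\label{s5}

\begin{prop}\label{whole}
Assume (M), or assume (S) and that $o$ is not a node. Then no line has two whole sides.
\end{prop}

We first look at planes.

\begin{lem}\label{plane}
Under the same assumptions, let $\lambda$ be a line in a plane $P$. Suppose that a whole side of $\lambda$ is cut out by lines of $P$ with at least two different rays. Then $P$ has exactly four rays $u,q,u',-q$, with $q$ inside the cone of $u$ and $u'$. There are an integer $e\ge2$ and coordinates $(t,y)$ on the universal cover of $P$ such that $\lambda$ is $t=0$, and the lines with rays $u$, $q$, $u'$ are respectively
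\[
t\in\Z,\qquad y\in\Z\setminus e\Z,\qquad y-et\in e\Z .
\]
On every line with ray $u$ or $u'$, the points with $y\in\Z$ form a whole side. On $\lambda$ this is the given side.
\end{lem}

\begin{proof}
We first show that $o\notin P$ in case (S). Suppose otherwise, and take $o$ as origin. No line contains $o$, and there is always just one class. Consider the crossing at a ray $q$ of $P$. The fibre through $o$ is inactive and carries $m-1$ nodes of $K_0$. On the other fibres of $K_+$, the lines with $w_j>0$ cut out exactly $K_+$. If there are at least three fibres, then by linearity these lines also meet the fibre through $o$ only in $K_+$. They meet it $m$ times, and once in each node, so one of them contains $o$. This is impossible, so there are two fibres. Thus the only line with ray $q$ is $q(s)\equiv\frac12$, with $q$ primitive. It contains two of the three points of order 2. At most two lines pass through a point, so $P$ has at most three lines. Their normals have sum zero, and no side has two rays.

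Now let $u$ be the ray of $\lambda$, and let $q$ be the nearest of the rays cutting out the given side. Turn $\omega$ from $u$ across $q$. The class $K_+$ of the side has both active and inactive nodes there. So the crossing is (1:1), and $K_0$ meets $\kappa\ge1$ fibres.

Choose a basis with $q=(0,1)$. Write the primitive normals of the lines transversal to the fibres as $c(1,\alpha)$ and $c'(-1,\alpha')$, with $c,c'>0$ and with $u$ of the first kind. Then $\sum c=\sum c'=m$. A fibre of $K_0$ carries $m$ of its nodes, each on one line of each kind. So the lines meet this fibre only in $K_0$, and a line $c(1,\alpha)$ has $c\kappa$ nodes in $K_0$. The number of all its nodes with $q$ inside their cone is $c\sum c'(\alpha+\alpha')_+$. Hence
\[
\sum c'(\alpha+\alpha')_+\ge\kappa\ \text{ for each }\alpha,\qquad
\sum c\,(\alpha+\alpha')_+\ge\kappa\ \text{ for each }\alpha'.
\]
For $\lambda$ the first inequality is an equality, because its side is whole. But $\lambda$ has the largest $\alpha$. So all $\alpha$ are equal. The second inequality now reads $\alpha+\alpha'\ge\kappa/m$, and the first says that equality holds on average. So all $\alpha'$ are equal and define one ray $u'$, and lines with rays $u$ and $u'$ meet only in $K_0$. The ray $-q$ must occur, because the normals have sum zero.

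Choose $y$ so that $K_+$ and $K_0$ lie over $y\in\Z$ and $y\in e\Z$. Every line with ray $q$ meets $\lambda$ in $K_+$, so these lines are the fibres $y\in\Z\setminus e\Z$. The lines with ray $u$ cut out $K_+$ on each fibre, so we may take them to be $t\in\Z$. The lines with ray $u'$ cover $K_0=\Z\times e\Z$, and they meet $t\in\Z$ and $y\in e\Z$ only in $K_0$. So their slope is $\pm e$, and we may take $+e$. The sides in the last assertion lie in $K_+$ or in $K_-$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{whole}]
Suppose that each side of some line is equally spaced and is cut out by parallel hyperplanes. Then $w/m$ is a period. So $m=1$ and $\A$ has a repeated point, which is excluded. Whole sides are equally spaced. It therefore suffices to show that every whole side is cut out by parallel hyperplanes.

If not, Lemma~\ref{plane} applies to some line and plane. Choose such a pair $\lambda\subset P_1$ for which $e=e_1$ is maximal. We claim that the hyperplanes inducing the ray $u'$ on $P_1$ are parallel in $E$. By symmetry the same then holds for $u$, and a line with ray $q$ contradicts the first paragraph.

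Suppose that the claim fails. Then two of these hyperplanes are not parallel in some other plane $P_2\supset\lambda$, and Lemma~\ref{plane} applies to $P_2$ too. We work in the three-dimensional space spanned by $P_1$ and $P_2$, with coordinates $(t_1,t_2,y)$. The side of $\lambda$ is $y\in\Z$. The rays $u'$ of the two planes cut out residue classes $I_1$ and $I_2$ on it, modulo $e_1$ and $e_2$. By the choice of $P_2$ there are $k_0\in I_1\cap I_2$ and $k_1\in I_1\setminus I_2$. By the maximality of $e_1$ there is also $k_2\in I_2\setminus I_1$.

Let $u_1,u_2$ be the normals of $t_1=0$ and $t_2=0$. A hyperplane $H$ parallel to $\lambda$ has normal $\alpha_1u_1+\alpha_2u_2$. Here $\alpha_1,\alpha_2\ge0$, since neither plane has a ray $-u$. Suppose that both are positive. Then $H$ meets $P_1$ in a line with a whole side, and $u_1,u_2$ induce opposite rays on the plane $H$. By Lemma~\ref{plane}, the hyperplanes of this side are parallel in $H$. Those that are also parallel in $P_1$ are then parallel in the whole three-dimensional space, contrary to the choice of $P_2$.

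So $\alpha_1\alpha_2=0$, and all planes $t_1\in\Z$ and $t_2\in\Z$ belong to the arrangement. So do $y=k_1+e_1t_1$ and $y=k_2+e_2t_2$. Four of these pass through the point
\[
\bigl((k_0-k_1)/e_1,\ (k_0-k_2)/e_2,\ k_0\bigr),
\]
which contradicts total non-resonance.
\end{proof}

\begin{thm}\label{monomial}
If $G$ is imprimitive, then $\HA$ is equivalent to a system of type I.
\end{thm}

\begin{proof}
By Proposition~\ref{blocks} we are in case (M). By Proposition~\ref{whole}, every crossing with an active line is (1:2). In particular all nodes of a class have the same cone. We show that the arrangement has the form $\ell_1,\dots,\ell_{d+2}\in\Z$, where the linear parts describe the relations among distinct collinear points. For $d=1$, take one form for each of the three classes.

Let $d\ge2$, and consider a plane with lines in at least three directions. Form the trivalent graph whose vertices are its (1:2) crossings and whose edges are its classes. Two crossings are adjacent exactly when their lines are not parallel, since two such lines have a common node. So at most three crossings lie outside any one direction. The number of vertices is even, hence equal to 4. If two of them had the same direction, both would have degree 2. So there are four directions, with one crossing each.

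Every index $i$ lies in a circuit with an index $j$ such that $b_i,b_j$ are independent. Take a line belonging to this circuit, and a plane through it on which $b_i,b_j$ remain independent. By the above, the three classes on the line are cut out in three different directions. So the hyperplanes parallel to $\gamma_i=0$ are exactly those through one class. They have a single ray and are equally spaced.

The arrangement is therefore given by conditions $\ell_j\in\Z$, with pairwise independent linear parts of sum zero. In the configuration defined by these linear parts, every circuit has three points, and any two points lie in a circuit. By circuit elimination, two such circuits with a common point are collinear. Hence all points are distinct and collinear.

So $E$ is given by $\sum\ell_j=h_0$ and $\sum k_j\ell_j=-\rho$. The determinant in Lemma~\ref{wall} depends only on the two sides of the line, so it equals $-e^{2\pi ih_0}$. It is also $-1$. Thus $h_0\in\Z$, and we may take $h_0=0$. Non-resonance gives $\rho\notin\Z$.
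\end{proof}

\section{Systems with symmetric monodromy}\label{s6}

\begin{thm}\label{symmetric}
Suppose that $n\ge9$ and $G\subset\C^*\times S_{n+1}$, where $S_{n+1}$ acts by its standard representation. Then $\HA$ is equivalent to a system of type II or III.
\end{thm}

Put $k=n+1$ and let $\chi$ be the projection to $\C^*$, so that $V\oplus\chi=\chi\otimes\C^k$.

\begin{lem}\label{chi}
We are in case (S), and $o$ is a node.
\end{lem}

\begin{proof}
Suppose that $\chi(g_F)\ne1$ for a singular face $F$. The fixed space of $g_F$ has dimension greater than $n/2$. An eigenvalue other than 1 of a permutation matrix has multiplicity at most $k/2$. So $\chi(g_F)=-1$ and $m_F=(n-1)/2$. By Lemma~\ref{mult}(a), $\vol(F)=2$, so $F$ is a circuit with $m=2$.

Cross a wall belonging to $F$. Every singular face on which $\chi$ ramifies is a circuit, so $\chi(g)=-1$. The simplices containing a maximal simplex of $F$ give active nodes, and their volume is at least $2m_F$ by the proof of Lemma~\ref{mult}. So there are $m_F$ active lines and one inactive node $v$.

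We argue as in Lemma~\ref{crossing}. The character $\chi$ of $\Pi_\omega$ does not occur in $V$, so there is one orbit $O$. All central eigenspaces have the same dimension, which must be 2. One of them is $\C\Phi_v\oplus\chi$, where $g$ has eigenvalues $1$ and $-1$. So $g$ is the transposition of $\bar O$. On one side of the wall we thus get two classes $K',K''$ with $K'\cap K''=\{v\}$. Each has one point on each of $k/2\ge5$ fibres.

Let $j$ be an index of this side. On these fibres the condition $\gamma_j\in\Z$ defines a coset of order $|w_j|k/2$. If $|w_j|=2$, it contains $K'$ and $K''$ with index 2, so they cannot meet in a single point. Hence there are two indices $j$, with $|w_j|=1$. For each, all but at most one point of the coset lies in $K'\cup K''$. Two cosets in a group of order at least 5 cannot omit exactly one element. So $v$ lies on both hyperplanes.

Thus the simplex of $v$ omits both points on one side of the circuit $F$. In the subdivision defined by the wall, it shares a facet with another cell, and all other cells are iterated pyramids over $F$. A facet of such a cell omits at most one point on each side of $F$. This contradiction shows that $\chi$ belongs to a monomial.

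If $o$ were not a node, there would always be a single class, and all sides would be whole. This contradicts Proposition~\ref{whole}.
\end{proof}

Take $o$ as origin. Let $w_1,\dots,w_d$ be the primitive directions of the lines through it, with signs such that the normals at $o$ are non-positive on them. Write points as $\sum x_iw_i$.

\begin{lem}\label{cycplane}
For $i\ne j$ there is a factorization $k=m_{ij}m_{ji}$, with both factors at least $2$, such that the lines of the $(x_i,x_j)$-plane are
\[
-nx_i\in\Z,\quad -nx_j\in\Z,\quad m_{ij}x_i+x_j\in\tfrac1{m_{ji}}\Z\setminus\Z,\quad x_i+m_{ji}x_j\in\tfrac1{m_{ij}}\Z\setminus\Z .
\]
\end{lem}

\begin{proof}
We represent rays by primitive vectors and write $[\,\cdot\,,\cdot\,]$ for the absolute determinant. Let $\lambda,\lambda'$ be the two lines through $o$, with rays $p,p'$. By Lemma~\ref{crossing} they are the only lines with these rays. All other crossings are (1:1), with $o\in K_0$. The rays $-p,-p'$ do not occur, since a class crossing there would have at least $2n>k$ points.

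Let $q_1,\dots,q_t$ be the rays met in going from $p$ to $p'$ outside the cone of $o$. Between $p$ and $q_1$ the only class is the subgroup of order $k$ of $\lambda$. So $p$ is the only ray on its side of $\R q_1$. Likewise $p'$ is the only ray on its side of $\R q_t$. If $t=1$, the circuit of a line with ray $q_1$ has two elements, which gives a repeated point. So $t\ge2$. It follows that no ray lies inside the cone of $p,p'$, and that all $q_l$ lie inside the opposite cone. Counting a side of $\lambda$ gives $[p,p']=n$.

Consider the crossing at $q_1$, where $m=[p,q_1]$. The nodes of $K_0$ lie on $\lambda$ and have $q_1$ inside their cone, so they do not lie on $\lambda'$. A fibre carrying $m$ such nodes would leave no room for its intersection with $\lambda'$. So $K_0$ lies on the fibre through $o$. It has $m$ points, of which $m-1$ are such nodes, and hence $[q_1,p']=1$. The lines with ray $q_1$ are $q_1\in\frac mk\Z\setminus\Z$. Similarly $[p,q_t]=1$, and with $m'=[q_t,p']$ the lines with ray $q_t$ are $q_t\in\frac{m'}k\Z\setminus\Z$.

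The latter lines meet $\lambda$ in the non-zero points of a group of order $k/m'$ contained in $K_0$. So $c=mm'/k$ is an integer, with $1\le c\le n$. The Pl\"ucker relation gives $n[q_1,q_t]=mm'-1=ck-1$. Hence $c\equiv1\pmod n$, so $c=1$. The rays $q_1$ and $q_t$ now account for a full side of $\lambda$, and $t=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{symmetric}]
If $d=1$, the classes are subgroups of orders $k$, $a$, $b$, with $a+b=k$. The last two have only $o$ in common. This is type II.

Let $d\ge2$. Put $M_1=1$ and $M_j=m_{1j}$ for $2\le j\le d$. By Lemma~\ref{cycplane}, the hyperplanes other than $-nx_j\in\Z$ are
\[
x_1+\sum_{j\ge2}c_jx_j=\xi,\qquad\xi\in\tfrac1k\Z\setminus\Z,
\]
where $c_j=k/M_j$ if $M_j\xi\in\Z$, and $c_j=1/M_j$ otherwise. For $2\le j<j'$ they have exactly two directions in the $(x_j,x_{j'})$-plane. This forces one of $M_j,M_{j'}$ to be a proper divisor of the other. After renumbering, $M_1\mid M_2\mid\dots\mid M_{d+1}=k$, with quotients $e_l=M_{l+1}/M_l\ge2$. Put
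\[
u_l=M_l\Bigl(\sum_{j\le l}\frac{x_j}{M_j}+k\sum_{j>l}\frac{x_j}{M_j}\Bigr).
\]
The hyperplanes with $\xi\in\frac1{M_{l+1}}\Z\setminus\frac1{M_l}\Z$ are $u_l\in\frac1{e_l}\Z\setminus\Z$. Moreover $u_{l+1}-e_lu_l=-nx_{l+1}$, with indices modulo $d$. This is type III.
\end{proof}

\section{Non-defective configurations}\label{s7}

With primitivity in hand, we can finish as Beukers and Heckman do.

\begin{proof}[Proof of Theorem~\ref{galois}]
By Theorem~\ref{monomial}, $G$ is primitive. By Proposition~\ref{blocks} and Clifford's theorem, each normal subgroup of $G$, or of its closure, is scalar or irreducible. Suppose that the identity component is scalar. The group $G$ is generated by conjugates of the $g_F$ and $g_a$, and these have an eigenvalue 1 by \eqref{sum} and Lemma~\ref{mult}. So they have finite order. Then $\det G$ is finite, and so is $G$. In the other case $\mathcal G$ is semisimple and irreducible.

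Let $\A$ be non-defective. Then $g_\A$ is a pseudo-reflection. Suppose that $G$ is finite and $n\ge9$. The conjugates of $g_\A$ generate an irreducible reflection group. By Shephard and Todd \cite{ST} it is $G(m,p,n)$ with $m\ge2$, or $S_{n+1}$. The first has a non-scalar characteristic abelian subgroup, which is impossible. In the second case $G\subset\C^*\times S_{n+1}$, and Theorem~\ref{symmetric} contradicts our hypothesis.

If $G$ is infinite, $\mathcal G$ is normalized by a pseudo-reflection. So it is $SL_n$, $Sp_n$ or $SO_n$, and for $n\ge3$ the last two require $\det g_\A=1$ and $\det g_\A=-1$ respectively (\cite[\S6]{BH}, \cite[Chapter 1]{Katz}). For $n\ge3$ we have $\mathcal G\ne SL_n$ exactly when $V^*\cong V\otimes\kappa$ for some $\kappa$. By (F1) and Lemmas~\ref{twist} and~\ref{mellin}, this means that the arrangement for $-\beta$ is a translate of that for $\beta$. That is the definition of symmetric.

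Finally, the solutions are Euler integrals of $(\sum z_ix^{a_i})^{h(\beta)}$ times a monomial, in $r-1$ variables \cite{GKZ90}. At a generic zero of $\Delta_\A$ the polynomial has one non-degenerate singular point. The twisted Picard--Lefschetz formula \cite{Pham} gives $\det g_\A=(-1)^{r-1}e^{2\pi ih(\beta)}$.
\end{proof}

\section{Arbitrary configurations with finite monodromy}\label{s8}

For defective $\A$, no local monodromy need be a pseudo-reflection. The next lemma provides elements with small $\nu$ instead.

\begin{lem}\label{finite}
For each $\varepsilon>0$, only finitely many configurations of reduced systems satisfy $\nu(g_F)\ge\varepsilon$ for all singular faces $F$.
\end{lem}

\begin{proof}
By Lemma~\ref{mult}(a), $\vol(F)\le1/\varepsilon$. So every circuit has $m\le1/\varepsilon$, which bounds its size and its coefficients. A triangulation of $F$ using all its points shows that the relations of $F$ have rank less than $\vol(F)$. As $F$ is not a pyramid, it is a union of fewer than $1/\varepsilon$ circuits. By \eqref{cover} and \eqref{sum}, $\A$ is a union of at most $1/\varepsilon$ singular faces. So $N$ is bounded. The circuits span $\lat\otimes\Q$, and this determines $\A$.
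\end{proof}

Suppose that $G$ is finite and permutes the factors of $V=W^{\otimes t}$, with $t\ge2$ and $\dim W=n_1$. In suitable bases, an element permuting all factors cyclically is
\[
g(v_1\otimes\dots\otimes v_t)=\theta v_t\otimes v_1\otimes\dots\otimes v_{t-1},
\]
with $\theta$ diagonal. Each cyclic orbit of basis tensors contributes at most one fixed vector, and only if the eigenvalues of $\theta$ along one period have product 1. Given the other entries, this leaves at most $f(\theta)n_1$ choices for the last one. Counting short orbits separately, and rescaling $\theta$ to treat other eigenvalues, we get
\begin{equation}\label{cyc}
f(g)\le\Bigl(\frac12+\frac1{2n_1}\Bigr)f(\theta),\qquad
f(g)\le\Bigl(\frac13+\frac1{n_1}\Bigr)f(\theta)\ \text{ if }t\ge3 .
\end{equation}
By Lemma~\ref{tensor}(a), every element that moves a factor has $\nu\ge\frac12(1-1/n_1)$. Every other non-trivial element has $\nu\ge1/n_1$.

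\begin{lem}\label{induced}
If in this situation $G$ is primitive, then $n_1<50$.
\end{lem}

\begin{proof}
Suppose that $n_1\ge50$. There are no pseudo-reflections, so $\A$ is not a singular face. Call a singular face \emph{moving} if $g_F$ moves a factor.

Suppose that every vertex lies in a moving face, and let $F$ be one such face. For a vertex $a$ of $F$ we have $\nu(g_a)+\nu(g_F)\ge1-1/n_1$. By \eqref{sum} and \eqref{cover}, $a$ lies in exactly one other singular face $F_a$. It is not moving, and it contains $\A\setminus F$. A vertex outside $F$ also lies in just one non-moving singular face. So all $F_a$ coincide, and they equal $\A$, a contradiction.

Hence some vertex $a_i$ lies in no moving face. Take $g_0,\dots,g_s$ as in Section~\ref{s3}. The conjugates of $g_1,\dots,g_s$ generate a non-scalar normal subgroup, which is irreducible. By Lemma~\ref{tensor}(b), $g_0$ must permute all factors cyclically. Let $\theta$ belong to $g_0$. For $j\ge1$ put $\nu_j=\nu(g_j)$, and let $\sigma_j$ be the sum of the values of $\nu$ on the scaled tensor factors of $g_j$. Up to scalars, the stabilizer of the first factor in $G_i$ acts on $W$ through the group generated by $\theta$ and one conjugate of each of these tensor factors. This action is irreducible. Therefore
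\[
\sum_{j\ge1}\sigma_j\ge f(\theta),\qquad\text{while}\qquad\sum_{j\ge1}\nu_j=1-\nu(g_0)\le f(g_0).
\]

If $t\ge3$, then $\sum\nu_j\le0.36f(\theta)$ by \eqref{cyc}. By \eqref{prod}, $e^{-2\sigma_j}\ge1-2\nu_j\ge e^{-4\nu_j}$. So $\sum\sigma_j\le0.72f(\theta)$, a contradiction.

If $t=2$, then \eqref{prod} gives $1-2\nu_j\le(1-\sigma_j)^2$, that is, $\nu_j\ge\sigma_j(1-\sigma_j/2)$. By \eqref{cyc}, some $\sigma_j$ is at least $1-1/n_1$. Then $\nu(g_0)+\nu_j\ge2\nu_j\ge1-1/n_1^2$. So only one singular face contains $a_i$, and by \eqref{cover} it is $\A$. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{schwarz}]
The three series are covered by Proposition~\ref{series} and Lemma~\ref{mellin}. Let $G$ be finite, and let $\HA$ be equivalent to no system in Table~\ref{tab}. Then $G$ is primitive. If $\A$ is not defective, then $n\le8$ by Theorem~\ref{galois}. In all cases we show that $\nu(g_F)$ is bounded below by an absolute constant. For this we may assume that $n$ is large.

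Let $Z$ be the group of scalars in $G$, and let $H/Z$ be a minimal normal subgroup of $G/Z$. Then $H$ is irreducible, so some commutator $y=[g_F,x]$ with $x\in H$ is non-trivial. We have $\nu(y)\le2\nu(g_F)$ and $|\mathrm{tr}\,y|\ge n(1-2\nu(y))$. If $y$ is scalar, then $\nu(y)=1$. If $y$ is not scalar and $H/Z$ is abelian, then $\mathrm{tr}\,y=0$. In both cases we are done.

Otherwise $H/Z$ is a product of $t$ isomorphic simple groups, and $G$ permutes the corresponding tensor factors of $V$. If $t\ge2$, Lemma~\ref{induced} gives $\nu(g_F)\ge\frac1{50}$. So let $L=[H,H]$ be quasisimple. Since $n$ is large, $L$ is of Lie type, or is $A_k$ or $2.A_k$ with $k>72^2$. In the first case $|\mathrm{tr}\,y|\le\frac{19}{20}n$ by Gluck's theorem (\cite{Glu}; see also \cite[\S3]{DHP}). For $2.A_k$, take $x$ above a suitable 3-cycle. Then $y$ is a non-central element of a subgroup $2.A_6$. The constituents of $V$ under this subgroup are faithful, of dimension at most 10, so $\nu(y)\ge\frac1{10}$.

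It remains to exclude $L=A_k$. By Theorem~\ref{symmetric}, $V$ is not the standard representation. So up to transposition, its Young diagram has more than 72 boxes in the first row and at least two other boxes. The image $B$ of $\pi_1(U_\omega)$ is abelian and has no multiple character on $V$. It acts on $\{1,\dots,k\}$.

Suppose that $B$ has an orbit $\Omega$ with $|\Omega|\ge9$. By the branching rule, $V$ has an $A_\Omega$-constituent that is neither trivial nor standard. Its dimension exceeds $|\Omega|$. It occurs in an irreducible $A_\Omega B$-submodule of $V$. The kernel of $B\to S_\Omega$ is central in $A_\Omega B$, so it acts on this submodule by scalars. The kernel has index $|\Omega|$ in $B$, so $B$ has a multiple character.

Otherwise let $\Omega$ be a union of nine orbits, so that $9\le|\Omega|\le72$. Then $V$ has an $A_\Omega B$-submodule which is, up to a character, the representation $(|\Omega|-2,2)$ or $(|\Omega|-2,1,1)$ of $S_\Omega$. In these, $B$ fixes subspaces of dimension at least $\binom92-9$ and $\binom82$ respectively. Again $B$ has a multiple character, a contradiction.

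By Lemma~\ref{finite}, only finitely many $\A$ remain. For each of them, Jordan's theorem bounds $|G/Z|$, since $G$ is primitive. The local monodromies have an eigenvalue 1, so their orders are bounded. Hence $\det G$ and $Z$ have bounded order. As $Z$ contains the scalars $e^{2\pi i\beta_j}$, there are finitely many $\beta$ modulo $\Z^r$.
\end{proof}

\end{document}
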